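\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\K{\mathbb K}\def\bL{\mathbb L}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cW{\mathcal W}
\def\fL{\mathfrak L}\def\ff{\mathfrak f}\def\fm{\mathfrak m}
\def\DQ{\mathcal{DQ}}\def\hW{\widehat{\mathcal W}}\def\Wr{\mathrm{Wr}}
\def\mh{\mu hom}\def\msh{\mu sh}\def\RHom{R\mathcal{H}om}
\def\Hom{\operatorname{Hom}}\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
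\def\Sp{\mathrm{Sp}}\def\Nil{\mathrm{Nil}}\def\loc{\mathrm{loc}}\def\can{\mathrm{can}}
\def\Ch{\C(\!(\hbar)\!)}\def\tr{\mathsf T}\def\ba{\boldsymbol\alpha}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\la{\lambda}\def\La{\Lambda}
\def\ep{\epsilon}\def\si{\sigma}\def\om{\omega}\def\Om{\Omega}\def\ot{\otimes}\def\ti{\tilde}
\newcommand{\heading}[1]{\begin{center}\textbf{#1}\end{center}}

\begin{document}
\title{\bf Fukaya categories of complex Lagrangians\\ and deformation quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite collection of compact complex Lagrangians in a compact complex symplectic manifold spans two categories. One is the Fukaya $A_\infty$-category of the real part of the symplectic form. The other is a dg category of deformation quantization modules, whose morphism spaces are given by perverse sheaves of vanishing cycles.

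We prove that the two are quasi-equivalent over the Novikov field, however the Lagrangians intersect. This is the duality predicted by Kapustin, in the case of smooth compact Lagrangians.

We deduce that Floer cohomology is the hypercohomology of Bussi's perverse sheaf, and that Smith's formality conjecture holds for such collections.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $(S,\Om)$ be a compact complex symplectic manifold of complex dimension $2n$. An {\it orientation} of a complex Lagrangian submanifold $L$ is a square root $K_L^{1/2}$ of its canonical bundle. For oriented Lagrangians $L,M$, Bussi \cite{Bu} glued the sheaves of vanishing cycles attached to local polarizations of $S$ into a perverse sheaf $P^\bullet_{L,M}$ on $L\cap M$; see also \cite{BBDJS}. Her paper ends with Joyce's expectation that the groups $\mathbb H^*(P^\bullet_{L,M})$ are comparable to Floer cohomology, and are the morphisms of a `Fukaya category' of complex Lagrangians.

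Given a finite set $\fL$ of compact connected complex Lagrangians, there are two candidates for this category. The first is the actual Fukaya category $\cF(\fL)$ of the real symplectic form $\om=\Re\Om$, studied by Solomon and Verbitsky \cite{SV}. Its objects are the members of $\fL$ with spin structures, and it is linear over the Novikov field $\K$. The second is the dg category $\DQ(\fL)$ over $\Ch$ of the simple deformation quantization modules attached to oriented members of $\fL$ by D'Agnolo and Schapira \cite{DS}. Gunningham and Safronov \cite{GS} proved that the morphisms in $\DQ(\fL)$ are given by $P^\bullet_{L,M}$.

Kapustin \cite{Ka} predicted that the two theories agree, and this is also part of the generalized Riemann--Hilbert correspondence proposed by Kontsevich and Soibelman \cite{KoSo}. Mladenov \cite[Conj.~1.5.3]{Ml} states it as a conjecture for K\"ahler Lagrangians with clean intersections. In \S\ref{s2} we prove it without either hypothesis.

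\medskip
\noindent\textbf{Theorem} {\it There is a quasi-equivalence of $A_\infty$-categories
$$\cF(\fL)\simeq\DQ(\fL)\ot_{\Ch}\K,$$
which for each $L\in\fL$ matches the spin structures on $L$ bijectively with the orientations of $L$.}
\medskip

The main difficulty is that polarizations exist only locally. Local polarizations suffice for constructing $P^\bullet_{L,M}$, because perverse sheaves form a stack. Gluing an $A_\infty$-equivalence would need infinitely many compatibilities. We avoid gluing altogether, as follows.

\begin{itemize}
\item[(i)] After stabilization, $TS$ becomes twice another symplectic bundle on a fibration over $S$ with fibre $\Sp(2k)/\Sp(k)$. This gives one {\it global\/} polarization of a larger symplectic manifold. The fibre has no reduced rational cohomology in degrees below $4k$.
\item[(ii)] Pulling back along this fibration changes neither category in degrees below $4k$. For the Fukaya category this is proved by lifting holomorphic polygons.
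\item[(iii)] In the resulting cotangent bundle, both categories are identified with the same category of microlocal sheaves. On one side we use the theorem of Ganatra, Pardon and Shende \cite{GPS3}. On the other we use microfunction solutions of microdifferential systems.
\item[(iv)] Polygons which leave a neighbourhood of the Lagrangians do not affect the result. Finally we let $k\to\infty$. Both limits are taken using orbits of algebraic groups.
\end{itemize}

In \S\ref{s3} we combine this with \cite{GS,Ml} to get two statements about Floer theory.

\medskip
\noindent\textbf{Theorem} {\it For all $L,M\in\fL$, with matching spin structures and orientations, $HF^{j+n}(L,M)\cong\mathbb H^j(P^\bullet_{L,M})\ot_\C\K$. If the members of $\fL$ are K\"ahler and have clean pairwise intersections, then $\cF(\fL)$ is formal.}
\medskip

The second statement is a conjecture of Smith, recorded in \cite{SV} and \cite[Conj.~1.5.2]{Ml}. We treat only smooth compact Lagrangians. The parts of Kapustin's proposal concerning singular Lagrangians and general holonomic modules are not addressed.

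\heading{Outline of the paper}

Section \ref{s1} contains three algebraic lemmas and the results we quote on Fukaya categories, microlocal sheaves and deformation quantization. Section \ref{s2} proves the main theorem, and \S\ref{s3} its consequences. Section \ref{s4} discusses earlier work and open questions.

\heading{Notations and conventions}

We write $Z=\bigcup_{L\in\fL}L$, and $\Sp(n)$ for the compact symplectic group. The Novikov field $\K$ consists of series $\sum c_iT^{E_i}$ with $c_i\in\C$ and real $E_i\to\infty$. It is algebraically closed, and contains $\Ch$ via $\hbar=T$. Sheaves are complexes of sheaves, and all functors are derived. The letter $T$ with a manifold denotes its tangent bundle.

Instead of being compact, $S$ may be a complete hyperk\"ahler manifold of bounded geometry. Curves of bounded energy which pass near $Z$ then stay in a compact set, and this is the only use we make of compactness.

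\section{Background material}\label{s1}

\subsection{Directed $A_\infty$-categories}\label{s1.1}

\begin{dfn}
Let $\cA$ be a cohomologically unital $A_\infty$-category, and $\ba=(\al_0,\al_1,\ldots)$ a finite or infinite sequence of objects, with repetitions allowed. The {\it directed category} $\cA^\to(\ba)$ has objects $0,1,\ldots$. Its complex $\hom(a,b)$ is $\cA(\al_a,\al_b)$ for $a>b$, is spanned by a strict unit for $a=b$, and is zero for $a<b$.

Functors between directed categories are always the identity on objects. Such a functor is an {\it $r$-equivalence} if it induces isomorphisms on $H^j$ for $j<r$.
\end{dfn}

Suppose there are finitely many objects, with fixed finite-dimensional graded morphism spaces. Then the collections of multilinear maps $(g^1,g^2,\ldots)$ with $g^i$ of degree $1-i$ and $g^1$ invertible form an affine algebraic group $G$. It acts linearly on the finite-dimensional space containing the directed $A_\infty$-structures, and its orbits there are their isomorphism classes.

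\begin{lem}\label{finite}
Let $\cA,\cB$ be $A_\infty$-categories over $\K$ with the same finite set of objects, with finite-dimensional cohomology, and with $H^0\hom(\al,\al)=\K$ for all $\al$. If $\cA^\to(\ba)\simeq\cB^\to(\ba)$ for every finite sequence $\ba$, then $\cA\simeq\cB$.
\end{lem}

\begin{proof}
Take strictly unital minimal models, and an infinite sequence $\ba$ in which each object occurs infinitely often. Let $I_m$ be the set of isomorphisms between the two directed categories on $(\al_0,\ldots,\al_m)$. It is a nonempty torsor under an algebraic group. The images of $I_{m'}\to I_m$ for $m'\ge m$ form a decreasing sequence of cosets of closed subgroups, so they stabilize. Hence $\varprojlim I_m\ne\emptyset$, and $\cA^\to(\ba)\cong\cB^\to(\ba)$.

Let $C$ be the set of nonzero classes in $H^0\hom(a,b)$ with $\al_a=\al_b$. Any isomorphism preserves $C$, so it suffices to show that $\cA^\to(\ba)[C^{-1}]\to\cA$ is a quasi-equivalence. Fix $a$, and take the homotopy colimit of the modules $\hom(a',-)$ over the later occurrences $a'$ of $\al_a$. This module has cohomology $H\cA(\al_a,\al_b)$ at $b$, so it inverts $C$. It differs from $\hom(a,-)$ by cones of elements of $C$. So it computes morphisms out of $a$ in the localization, as in \cite[\S3]{GPS1}.
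\end{proof}

\begin{lem}\label{trunc}
Let $\cC,\cC'$ be directed categories over a field, with objects $0,\ldots,m$ and cohomology in degrees $[0,d]$. If they are joined by a zigzag of $r$-equivalences with $r>md$, then $\cC\simeq\cC'$.
\end{lem}

\begin{proof}
Take minimal models of all terms of the zigzag. In each, the part of degree $<r$ lies in degrees $[0,d]$. Operations and components of functors have at most $m$ inputs, so they send this part to degrees $\le md<r$. Thus it is a subcategory, and the functors restrict to isomorphisms between these subcategories.
\end{proof}

\begin{lem}\label{comma}
Let $A:\cA\to\cC$ and $B:\cB\to\cC$ be dg functors, where $\cA,\cB$ have the same objects. Let $e_\al:A\al\to B\al$ be closed morphisms of degree zero such that the induced maps $\cA(\al,\be)\to\cC(A\al,B\be)\leftarrow\cB(\al,\be)$ are quasi-isomorphisms. Then $\cA\simeq\cB$.
\end{lem}

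\begin{proof}
The homotopy fibre products of these pairs of maps form a dg category, which projects quasi-isomorphically to $\cA$ and to $\cB$.
\end{proof}

\subsection{Fukaya categories of complex Lagrangians}\label{s1.2}

Choose a real analytic reduction of the structure group of $TS$ to $\Sp(n)$. It gives a metric, and orthogonal almost complex structures $J_\theta$ with $\Om(v,J_\theta v)=e^{i\theta}|v|^2$. They are $\om$-tame for $|\theta|<\pi/2$. It also gives a complex volume form for $J_0$, whose phase is constant on the Grassmannian $\Sp(n)/\mathrm U(n)$ of complex Lagrangian subspaces. We grade all $L\in\fL$ by the same constant.

Let $U$ be a regular neighbourhood of $Z$, which we shrink whenever convenient. As $\Om$ vanishes on each simplex of a subanalytic triangulation of $Z$, it has a real analytic primitive $\la$ on $U$. The integrals of $\la$ over loops in $Z$ define a class in $H^1(Z;\C)=H^1(U;\C)$, which we subtract. Then there is a {\it continuous} function $h$ with
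\begin{equation}\label{prim}
h:Z\to\C,\qquad \la|_L=d(h|_L)\quad\text{for all }L\in\fL.
\end{equation}
This is the contactification of D'Agnolo and Kashiwara \cite{DK}.

A surface $u$ with boundary in $U$ has a {\it period\/} $\int u^*\Om-\int_{\partial u}\la$, depending only on its class in $H_2(S,U;\Z)$. Surfaces of bounded area with boundary in a sufficiently small fixed neighbourhood of $Z$ have only finitely many periods. Indeed, $H^2(S,U;\R)$ is spanned by closed forms vanishing near $Z$, and their integrals are bounded. Fix $|\theta|<\pi/2$ such that $e^{i\theta}\R$ contains no nonzero period. We call $\int u^*\om$ the {\it energy} of $u$. The next lemma is due to Solomon and Verbitsky \cite{SV} in the hyperk\"ahler case.

\begin{lem}\label{const}
Let $u$ be a $J_\theta$-holomorphic map of finite energy, defined on the sphere or on a closed disc minus finitely many boundary points. Suppose each boundary component is mapped into a member of $\fL$. Then $u$ is constant.
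\end{lem}

\begin{proof}
It suffices to show that $\int u^*\Om=e^{i\theta}\operatorname{area}(u)$ is a period. This is clear if there are no punctures. Otherwise, by the length--area argument there are shrinking half-circles around each puncture whose images have length tending to zero. Cutting along them gives surfaces $u_j$. By \eqref{prim} and uniform continuity of $h$ we have $\int_{\partial u_j}\la\to0$. So the periods of $u_j$ tend to $\int u^*\Om$, and they lie in a finite set.
\end{proof}

In particular there are no nonconstant $J_\theta$-holomorphic discs or spheres, and $c_1(S,J_\theta)=0$. So the Fukaya category $\cF(\fL)$ is defined by the classical method of \cite{Se}, with Novikov coefficients and zero bounding cochains. An object $\al$ is a Lagrangian $L_\al\in\fL$ with a spin structure. If $L_\al=L_\be=L$, then $HF^*(\al,\be)$ is the cohomology of $L$ twisted by the difference of the spin structures.

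We use only the following description of its directed subcategories. Fix $\ba=(\al_0,\ldots,\al_m)$. {\it Floer data} for $\ba$ consist of:
\begin{itemize}
\item Hamiltonian diffeomorphisms $\varphi_a$ such that the $L'_a=\varphi_a(L_{\al_a})$ are pairwise transverse, with no triple points;
\item a generic consistent family of domain-dependent tame almost complex structures, equal to $\varphi_{a*}J_\theta$ along the side mapped to $L'_a$.
\end{itemize}
We always take the data {\it small\/}: the Hamiltonians are $C^\infty$-close to zero, and the almost complex structures to $J_\theta$. On ends and necks of the domains, derivatives are measured in strip coordinates. Counting rigid polygons $u$ with weight $T^{\int u^*\om}$ defines a directed category $\cC$. Its generators have degrees in $[0,2n]$, since the gradings are nearly constant.

Besides the usual transversality, compactness, gluing and orientation theory, we use three standard facts.
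\begin{itemize}
\item[(F1)] $\cC\simeq\cF(\fL)^\to(\ba)$; see \cite[\S10]{Se}.
\item[(F2)] Two choices of small Floer data are related by a quasi-isomorphism whose coefficients have valuation $\ge-c$, where $c$ is independent of the data. The same bound holds for a homotopy inverse of its linear term and for the two chain homotopies. This is the energy estimate for continuation equations with bounded Hamiltonian terms; see \cite[\S8]{Se} and \cite{BCS}.
\item[(F3)] {\it Monotonicity} \cite{Si}. A nonconstant curve which passes through the centre of a small ball of radius $r$ and is proper in it has energy at least $cr^2$. The curve may have boundary on one Lagrangian. The proof uses only an inequality $|du|^2\le C\,u^*\om$, so it applies to uniformly tame domain-dependent structures. The constant is uniform under small perturbations of the Lagrangian.
\end{itemize}

\begin{dfn}\label{local}
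For small Floer data we have $\Re\la|_{L'_a}=dh_a$, with $h_a\circ\varphi_a$ uniformly close to $\Re h$. The energy of a polygon contained in $U$ is a signed sum of the numbers $(h_a-h_b)(x)$ at its corners. As $h$ is continuous, this tends to zero with the data. By (F3) such polygons stay close to $Z$. Counting them with weight $1$ defines the {\it local category} $\cC^\loc$, a directed category over $\Z$.
\end{dfn}

\subsection{Microlocal sheaves and wrapped Fukaya categories}\label{s1.3}

For a real manifold $V$, let $\msh$ be the sheaf of dg categories on the cosphere bundle $S^*V$ obtained by sheafifying the quotients of the category of sheaves on $V$ by microsupport conditions \cite{KS1,NS}. Its objects are {\it microsheaves}, and its sheaves of morphisms are $\mh$. Contact transformations act locally on $\msh$ and preserve simple objects. Simple objects along a smooth Legendrian are locally unique up to shift \cite[Ch.~VII]{KS1}. Compactly supported contact isotopies act on sheaves \cite{GKS}, and we use the following properties \cite{Gu}, \cite[\S4]{KL}.

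\begin{thm}\label{isot}
Let $F,G$ be constructible sheaves with compact support, and let $G_s$, $0\le s\le1$, be obtained from $G=G_0$ by a contact isotopy. Write $SS$ for microsupport in $S^*V$.

\noindent{\bf(a)} If $SS(F)\cap SS(G_s)=\emptyset$ for all $s$, then $\Hom(F,G_s)$ is independent of $s$.

\noindent{\bf(b)} A nonnegative isotopy gives a continuation map $G\to G_1$, which is invertible in $\msh$ on any open set where the Hamiltonian vanishes. It induces the isomorphism in {\bf(a)}, and likewise with $F,G$ exchanged. For a positive isotopy, $\Hom(F,G)\to\Hom(F,G_1)$ is an isomorphism as soon as the microsupports are disjoint for $s>0$.

\noindent{\bf(c)} For a negative isotopy with disjoint microsupports for $s>0$, there is an exact triangle
$$\Hom(F,G_1)\to\Hom(F,G)\to R\Gamma(S^*V,\mh(F,G)).$$
\end{thm}

Let $\Wr(T^*V,\ff)$ be the wrapped Fukaya category stopped at a closed set $\ff\subset S^*V$. If $V$ is spin, its objects are exact graded spin Lagrangians which are cylindrical and disjoint from $\ff$ at infinity. Morphisms are computed as a direct limit of Floer cohomologies over positive wrappings of the first argument. A positive isotopy whose boundary at infinity converges into $\ff$ is cofinal. Floer cohomology is invariant under isotopies which keep the boundaries at infinity disjoint \cite{GPS1,GPS2}.

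\begin{thm}[{\cite[Th.~1.1]{GPS3}}]\label{gps}
Let $V$ be real analytic and $\ff\subset S^*V$ closed, subanalytic and isotropic. There is a fully faithful functor $\bL\mapsto F_\bL$ from $\Wr(T^*V,\ff)^{\rm op}$ to the compact objects in the dg category of sheaves of $\Z$-modules with $SS\subset\ff$. If $v$ is not in the image of $\ff$, the stalk of $F_\bL$ at $v$ is the wrapped Floer complex from $\bL$ to $T^*_vV$.
\end{thm}

\subsection{Microdifferential modules and deformation quantization}\label{s1.4}

Let $W$ be a complex manifold with a square root of $K_W$. Put $X=W\times\C$, and use coordinates $(x,t;\xi,\tau)$ on the part $\tau\ne0$ of $T^*X$. Let $\cE$, $\widehat\cE$ and $\cE^\R$ be the rings of microdifferential, formal microdifferential and microlocal operators. We write $\tau=\partial_t=\hbar^{-1}$. The commutant $\cW\subset\cE$ of $\tau$ descends along $(x,t;\xi,\tau)\mapsto(x;\xi/\tau)$ to $T^*W$. Its formal version is $\hW$.

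These rings glue to a canonical algebroid $\hW_S$ on any complex symplectic manifold \cite{PS}. An oriented Lagrangian carries a canonical simple $\hW_S$-module \cite{DS}. Both constructions are compatible with open symplectic embeddings and external products; see also \cite{KS3,GS}. The full dg subcategory on the modules of the oriented members of $\fL$ is $\DQ(\fL)$. Its cohomology is finite-dimensional, with $H^0\operatorname{End}=\Ch$ \cite{KS3,GS}. It lies in degrees $[0,3n]$, since the modules have local free resolutions of length $n$ and $\dim_\R Z=2n$.

We need the following description of these modules from \cite{DS}. Let $L\subset T^*W$ be an oriented Lagrangian on which the Liouville form $\la_\can$ has a primitive $H$. Let $\La^c\subset T^*X$ be its conic lift, on which $t=-H$. Then the module of $L$ is $\widehat\cN:=\hW\ot_\cW\cN$, for a simple $\cE$-module $\cN$ along $\La^c$. Where $L$ is the graph of $df$, with $H=f$, we have
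\begin{equation}\label{graph}
\cN\cong\cN_f\ot_{\Z_2}Q_f,\qquad \cN_f=\cE\big/\textstyle\big(\cE(t+f)+\sum_j\cE(\partial_j-\tau\,\partial_jf)\big).
\end{equation}
Here $Q_f$ is the principal $\Z_2$-bundle comparing $K_L^{1/2}$ with $K_W^{1/2}$.

\begin{thm}\label{reg}
{\bf(a)} {\rm(Kashiwara--Kawai \cite[Ch.~VI]{KK})} For regular holonomic $\cE$-modules $\cN,\cN'$ near $p$, the natural maps from $\RHom_\cE(\cN,\cN')_p$ to
$$\RHom_\cE(\cN,\widehat\cE\ot_\cE\cN')_p\quad\text{and}\quad R\Gamma\big(\C^*p,\RHom_\cE(\cN,\cE^\R\ot_\cE\cN')\big)$$
are isomorphisms.

\noindent{\bf(b)} {\rm(Sabbah--Saito \cite{SS}; see also \cite{GS})} If $f(x)=0$, the cohomology groups of the stalk at $x$ of $(\Om^\bullet_W(\!(\hbar)\!),d-\tau\,df)$ are finite-dimensional over $\Ch$, and the connection $\partial_\tau-f$ on them is regular.
\end{thm}

Outside the zero section, the microlocalization $\mu_X\cO_X$ is concentrated in one degree \cite[Th.~8.1]{KS2}, \cite[Th.~2.6.1]{KSIW}. So $\mh(\cO_X,\cO_X)=\RHom(\mu_X\cO_X,\mu_X\cO_X)$ has no negative cohomology. The action $\cE^\R\to H^0\mh(\cO_X,\cO_X)$ therefore lifts uniquely to a morphism of sheaves of dg algebras. As in \cite[Cor.~8.2]{KS2}, we get a functor of sheaves of dg categories
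$$\Phi=\mh(-,\cO_X):\msh^{\rm op}\longrightarrow\cE^\R\text{-modules}.$$

A complex contact transformation can be quantized locally so as to respect $\msh$, the object $\cO_X$, the rings $\cE\subset\cE^\R$ and their action \cite[\S11.4]{KS1}, \cite{Wa}. By uniqueness of the lift, it respects $\Phi$. It follows that for each simple $\cE$-module $\cN$ there is locally a simple microsheaf $G$ with the same support such that
\begin{equation}\label{sol}
\Phi G\cong\cE^\R\ot_\cE\cN,\qquad \mh(F,G)\xrightarrow{\ \sim\ }\RHom_\cE(\cN,\Phi F)\quad\text{for all }F.
\end{equation}
Indeed, we may assume $\cE^\R\ot\cN=\cE^\R\ot\cN_0$, and take $G=\C_{\{t=0\}}[-1]$. The first isomorphism is then the definition of holomorphic microfunctions. The second holds because $G$ is the solution complex of the $\cD_X$-module generated by $\delta(t)$.

\section{Comparing Floer theory and deformation quantization}\label{s2}

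\begin{thm}\label{main}
Let $(S,\Om)$ be a compact complex symplectic manifold, and $\fL$ a finite set of compact connected complex Lagrangian submanifolds. There is a bijection $\si$ from spin structures to orientations on each member of $\fL$, and a quasi-equivalence
$$\cF(\fL)\simeq\DQ(\fL)\ot_{\Ch}\K$$
which is $\si$ on objects.
\end{thm}

By Lemma \ref{finite} we can work with one sequence $\ba=(\al_0,\ldots,\al_m)$ at a time, where $m\ge1$. Fix it, and fix an integer $k$ with $4k>3nm$. In \S\ref{s2.1}--\S\ref{s2.4} we identify $\cC^\loc$ with a directed subcategory of $\DQ(\fL)$. In \S\ref{s2.5} we compare $\cC^\loc$ with $\cC$ and finish the proof.

\subsection{A global polarization after stabilization}\label{s2.1}

Put $S'=S\times T^*\C^{2k-n}$, of complex dimension $4k$, with symplectic form $\Om'$. Along $S=S\times0$ its tangent bundle has structure group $\Sp(n)\subset\Sp(2k)$. Using the inclusions $\Sp(k)\subset\mathrm U(2k)\subset\Sp(2k)$, let
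$$\pi:B\to U$$
be the associated bundle with fibre $\Sp(2k)/\Sp(k)$. Then $\pi^*TS'=E\oplus E^*$ is a sum of complex Lagrangian subbundles with structure group $\Sp(k)$.

The inclusion $\Sp(k)\subset\Sp(2k)$ is conjugate to the diagonal one, so it acts as multiplication by $2$ on $\pi_{4j-1}\ot\mathbb Q$ for $j\le k$. Hence the fibre of $\pi$ is simply connected, and its reduced rational cohomology vanishes in degrees $\le4k+2$.

Write $B_L=\pi^{-1}(L)$ and $B_Z=\pi^{-1}(Z)$. Let $B_L^\circ\subset B_L$ be the open set where $E^*$ is transverse to $T(L\times\C^{2k-n})$. Lagrangian subspaces transverse to a given one form an affine space, and $\mathrm U(2k)/\Sp(k)$ is connected. So $B_L^\circ\to L$ is a bundle with connected fibres, and
\begin{equation}\label{pi1}
\pi_1(B_L^\circ)\longrightarrow\pi_1(B_L)=\pi_1(L)\quad\text{is surjective.}
\end{equation}

Let $N$ be the total space of $E\to B$. It is spin, since $TN$ is a sum of bundles with simply connected structure groups. Let $B^c$ be a small complexification of $B$, and $N^c\to B^c$ the holomorphic extension of $E$. The canonical bundles of $B^c$ and $N^c$ are trivial. We embed $B$ in $S'\times B^c\subset S'\times T^*B^c$ by $b\mapsto(\pi(b),b)$.

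\begin{prop}\label{kappa}
There is a holomorphic symplectic embedding $\kappa$ of a neighbourhood of $B$ in $S'\times T^*B^c$ into $T^*N^c$. It commutes with the projections to $B^c$ and with translation by covectors of $B^c$, and $\kappa^*\la_\can|_B=\pi^*\la$. At $b\in B$, the tangent space to the cotangent fibre pulls back to $E_b^*\oplus T_b^*B^c$.
\end{prop}

\begin{proof}
There are holomorphic Darboux charts $\phi_x:(T_xS',0)\to(S',x)$, tangent to the identity and depending real analytically on $x\in U$. To get them, choose a holomorphic connection on the pullback of $TS$ to a Stein neighbourhood of the diagonal in $S\times\bar S$. Take its exponential maps along the slices $S\times\{\bar x\}$, and correct them by Moser's method with the radial homotopy.

Compose $\phi_{\pi(b)}^{-1}$ with the projection $E\oplus E^*\to E$, and extend holomorphically in $b$. This gives a holomorphic submersion $q:\mathcal U\to N^c$ over $B^c$, on a neighbourhood $\mathcal U$ of $B$ in $S'\times B^c$. Its fibres are Lagrangian balls in the slices $S'\times\{b\}$.

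Extend $\pi^*\la$ holomorphically to the locus of centres of the charts, which is a copy of $B^c$. The radial homotopy then gives a holomorphic primitive $\Theta$ of $\Om'$ on $\mathcal U$ with $\Theta|_B=\pi^*\la$. It is closed on the fibres of $q$. Subtract the differential of the fibrewise primitive vanishing at the origins of these fibres. Now $\Theta$ vanishes on the fibres of $q$, so its values are covectors on $N^c$. Define
$$\kappa(y,b,\xi)=\Theta(y,b)+\xi\in T^*_{q(y,b)}N^c.$$
Then $\kappa^*\la_\can=\Theta+\xi\,db$, so $\kappa$ is symplectic. It is injective on $B$, hence near $B$. The other assertions are read off from the formula.
\end{proof}

Near $B_L$, put $L^c=\kappa(L\times\C^{2k-n}\times B^c)$. On it $\la_\can$ has a primitive $H_L$ equal to $h\circ\pi$ on $B_L$. Near $B_L^\circ$, the Lagrangian $L^c$ is a graph. Restricting to real $b$ and reducing gives a real symplectic embedding $\kappa_\R$ of a neighbourhood of $B$ in $S'\times T^*B$ into $T^*N$.

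For Floer theory we need closed Lagrangians. Let $\nu=TU\oplus\C^{2k-n}$, a real bundle of rank $e=4k+2n$. Let $Q\to U$ be the fibre product of $B$ with the unit sphere bundle of $\nu\oplus\R$. It contains $B$ as the set of south poles. Its vertical tangent bundle is spin, and its fibre
$$Y=\Sp(2k)/\Sp(k)\times S^e\quad\text{has}\quad \ti H^j(Y;\C)=0\text{ for }j\le4k.$$

Choose a real analytic connection on $Q$, viewed as a projection $A$ onto the vertical tangent bundle. On the vertical cotangent bundle, with fibre coordinate $p$, put
\begin{equation}\label{coupling}
\ti\la=\Re\la+\langle p,A\rangle.
\end{equation}
Then $d\ti\la$ is symplectic on a neighbourhood $\ti U=\{|p|<r_0\}$ of $Q$. The grading of $U$ and the cotangent fibres of $Y$ define a grading on $\ti U$. Each $\ti L=Q|_L$ is a closed exact Lagrangian in $\ti U$, and inherits gradings and spin structures from $L$. In the contact manifold $(\ti U\times\R,dz+\ti\la)$ consider
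$$\La_L=\{(y,-\Re h(y)):y\in\ti L\},\qquad\La=\textstyle\bigcup_L\La_L.$$
The projection $\La\to Q|_Z$ is a homeomorphism, so we may regard $B_Z$ as a subset of $\La$.

Put $V=N\times\R$. We view $J^1N=T^*N\times\R$, with contact form $dt+\la_\can$, as the part $\tau>0$ of $S^*V$.

\begin{prop}\label{iota}
A neighbourhood of $\La$ has a strict open contact embedding $\iota$ into $J^1N$, which preserves gradings and commutes with small translations. Near $B_L$ it maps $\La_L$ onto the lift of $\kappa_\R(L\times\C^{2k-n}\times B)$ with $t=-\Re H_L$. After an arbitrarily small contact isotopy, $\iota$ becomes real analytic, still strict and commuting with translations.
\end{prop}

\begin{proof}
Consider a neighbourhood $D$ of $B$ in $S\times\C^{2k-n}\times B$, fibred over $S$ by the first projection. It is identified over $U$ with a disc bundle in $B\times_U\nu$. The form $\kappa_\R^*\la_\can|_D-\Re\la$ is closed and vanishes on $B$, so it is exact. Since $\dim D=4n+\dim Y$ and $\dim T^*N=4n+2\dim Y$, the image of $D$ is coisotropic. By the coisotropic neighbourhood theorem \cite{Go}, a neighbourhood of it is exact symplectomorphic to a neighbourhood of the zero section in the vertical cotangent bundle of $D$, with a form of type \eqref{coupling}. We use here the product of a connection on $B$ and an orthogonal connection on $\nu$.

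Take a small $\mathrm O(e)$-invariant Legendrian sphere in $J^1\R^e$, whose front is a lens with a flat bottom. It agrees with the zero section near its south pole. The moment map of $\mathrm O(e)$ vanishes on it, so the connection term in \eqref{coupling} vanishes on the associated sphere bundle. Its Lagrangian projection therefore gives an immersion $Q\to T^*N$ which agrees with $\kappa_\R$ near $B$, and pulls $\la_\can$ back to $\Re\la$ plus an exact form.

Apply \cite{Go} again and decrease $r_0$. We get an immersion $j:\ti U\to T^*N$ with $j^*\la_\can=\ti\la+dg$ and $g|_B=0$. Put $\iota(y,z)=(j(y),z-g(y))$. This is a strict local contactomorphism. It is injective on the compact set $\La$, because the Legendrian sphere is embedded. Hence it is injective near $\La$.

Along $B$, the grading of $T^*N$ is defined by the polarization $E^*\oplus T^*B$. That of $\ti U$ is the product of the gradings of $S'$ and $T^*B$. They agree, because the complex Lagrangian subspaces $E^*_b$ have constant phase. As $H^1(\ti U;\Z)=H^1(B;\Z)$, they agree on $\ti U$.

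Finally, approximate $j,g$ by real analytic $j',g'$. Moser's method, applied to the analytic forms $\ti\la$ and $j'^*\la_\can-dg'$, gives an analytic correction.
\end{proof}

\subsection{Lifting holomorphic polygons}\label{s2.2}

Take sufficiently small Floer data for $\ba$. We first lift them to $\ti U$.

Choose functions $f_a$ on $Q|_{L'_a}$ such that, for each $x\in L'_a\cap L'_b$, the function $f_a-f_b$ on the fibre $Y_x$ is Morse, with one local minimum and one local maximum. Write $df_a=d^hf_a+d^vf_a$ for the horizontal and vertical parts. As the $L_a'$ have only transverse double points, there is a horizontal $1$-form $\eta$ on $Q$ restricting to $d^hf_a$ on each $Q|_{L'_a}$. For $\delta>0$ let $\ti L'_a\subset\ti U$ be the graph of $\delta\,d^vf_a$. It is fibred over $L'_a$, and
$$(\ti\la+\delta\eta)|_{\ti L'_a}=d(h_a+\delta f_a).$$
We choose $\delta$ small after all other choices. Then Moser's method identifies $\ti\la+\delta\eta$ with $\ti\la$ up to a small exact form, and turns the $\ti L'_a$ into small, pairwise transverse, exact perturbations of the $\ti L_{\al_a}$.

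We use almost complex structures on $\ti U$ which make the projection to $U$ holomorphic, and which are close to the sum of the horizontal lift and a fixed compatible structure on the fibres. Off-diagonal terms are allowed, so a generic choice is regular. These structures are uniformly tame if $r_0$ is small. As in Definition \ref{local} we get a directed category $\ti\cC^\loc$.

The generators over $x$ are those of a Floer complex in $T^*Y_x$ computing $H^*(Y)$, with degrees shifted up by $\deg x$. Exactly one of them, $e_x$, has degree $\deg x$. We orient it so that it represents the unit.

\begin{prop}\label{lift}
The map $x\mapsto e_x$ is a strict $A_\infty$-functor $\cC^\loc\to\ti\cC^\loc$. Over $\C$ it is a $4k$-equivalence.
\end{prop}

\begin{proof}
Consider a rigid polygon in $\ti U$ with inputs $e_{x_1},\ldots,e_{x_r}$ and output over $x_0$. Let $u$ be its projection. If $u$ is constant then $r=1$, and the polygon is a strip in a fibre. These strips contribute zero in total, as the unit is closed. If $u$ is nonconstant, regularity in $U$ gives $\deg x_0\ge\sum\deg x_i+2-r$. The right hand side is the degree of the output, which is at least $\deg x_0$. So $u$ is rigid and the output is $e_{x_0}$.

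The linearized operator of a lift is an extension of that of $u$ by a vertical operator, and the spin structures split accordingly. So the sign of the lift is the sign of $u$ times the vertical sign. We must show that for each rigid $u$ the vertical signed count of its lifts is $1$.

Write the domain of $u$ as the closed unit disc $\Delta$ minus the corners. Trivialize $u^*Q\cong\Delta\times Y$, using local trivializations of $Q$ near the corners. Lifts become solutions of an inhomogeneous Cauchy--Riemann equation for maps to $T^*Y$. Their boundary values lie on the graphs of $\delta\,dg_w$, for a family of functions $g_w$ on $Y$ indexed by $w\in\partial\Delta$.

For $0\le c\le1$ put $u_c(w)=u(cw)$. Pull back the trivialization, and consider the holomorphic lifts $v$ of $u_c$ satisfying the same boundary conditions in the fibre. By Stokes' theorem,
$$\int v^*d\ti\la=\int u_c^*\om+\int_{\partial\Delta}\langle p,A\,dv\rangle.$$
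Near a corner $w_0$ we have $|du(w)|=O(|w-w_0|^{\mu-1})$ for some $0<\mu<1$. Hence the connection form of $u_c^*Q$ has bounded $L^1$-norm on $\partial\Delta$, uniformly in $c$, and $\partial_wg_w$ is integrable. On each side, the integrand of the boundary term is $\delta$ times the total derivative of $g_w$ along $v$, corrected by these two quantities. So the boundary term is $O(\delta)$.

Thus $v$ has energy at most $\int u^*\om+O(\delta)$, which is small. Its boundary lies in $|p|=O(\delta)$. By (F3) it stays in $|p|<r_0/2$. The fibres are exact, so the moduli spaces parametrized by $c$ are compact up to breaking of strips. The units are closed, and the fibre complexes have no generators of negative degree. So the count with units at all corners does not depend on $c$.

For $c=0$ this count computes, in the Floer cohomology of the zero section of $T^*Y$, the product of $r$ units, or for $r=1$ the continuation of the unit. So it equals $1$. This proves the first assertion.

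Filter the cokernel of $x\mapsto e_x$ by $\deg x$. The associated graded complex has cohomology $\bigoplus_x\ti H^{*-\deg x}(Y;\C)$, which vanishes in degrees $\le4k$. This proves the second.
\end{proof}

\subsection{From Floer theory to microsheaves}\label{s2.3}

In this subsection we use the analytic version of $\iota$, so that $\La\subset S^*V$ is a compact subanalytic Legendrian. Its image in $V$ is its {\it front}, which meets each vertical line in a finite set. Let $\tr_c$ denote translation by $c$ in $t$. Since $\La$ is a graph over $Q|_Z$, there is $\rho>0$ such that the $\tr_c\La$ with $|c|\le4\rho$ lie in the image of $\iota$ and are pairwise disjoint. Choose a sufficiently small $0<\ep<\rho$, and put
$$\ff=\La\cup\tr_\ep\La.$$

On the cone over the image of $\iota$, the Liouville form of $T^*V$ is $e^s(dz+\ti\la)$. Given an exact Lagrangian $L'\subset\ti U$ with primitive $h'$, and a curve $\ga$ in the $(\zeta,s)$-plane, we get an exact Lagrangian
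$$L'*\ga=\{(y,\zeta-h'(y),s):y\in L',\ (\zeta,s)\in\ga\}.$$
Fix a U-shaped curve $\ga$, consisting of a graph over $0<\zeta<\ep$ and two vertical ends $s\to+\infty$ at $\zeta=0$ and $\zeta=\ep$. For $0<c<\ep/2$, the Lagrangians $\tr_{-c}(\ti L_\al*\ga)$ all define the same object $\bL_\al$ of $\Wr(T^*V,\ff)$. Letting $c\to0$ is a cofinal wrapping. Let $F_\al$ be the sheaf given by Theorem \ref{gps}.

\begin{lem}\label{simple}
The sheaf $F_\al$ is constructible, and is supported in the union of the fronts of $\tr_c\La_{L_\al}$ for $0\le c\le\ep$. Near $\La$ it is a simple microsheaf of $\Z$-modules along $\La_{L_\al}$. Its shift along $B^\circ_{L_\al}$ is independent of $\al$.
\end{lem}

\begin{proof}
Off the front of $\ff$, the stalk at $v$ has cohomology $HF^*(\ti L_\al*\ga,T^*_vV)$. This is finitely generated, and vanishes outside the stated set. As $\ff\subset\{\tau>0\}$, the stalk at any other point equals the stalk just above it. This proves the first assertion.

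Over a dense open subset of the top-dimensional part of its front, $\La$ is the unique lift of the front. So for each $L$ we can choose $p_L\in\La_L$ close to $B_L^\circ$, lying on no other component, such that no other point of $\La$ has the same image in $V$. For small $\ep$, the front of $\ff$ near this image consists of two parallel smooth sheets. Below them the stalk of $F_\al$ is zero. Between them, $T^*_vV$ meets $\ti L_\al*\ga$ once transversely if $L=L_\al$, and otherwise not at all. So $F_\al$ is simple at $p_{L_\al}$, and the other $p_L$ are not in its microsupport.

The complement in $\La_L$ of the other components is connected, because distinct members of $\fL$ meet in proper complex analytic subsets. Involutivity of microsupports \cite[Th.~6.5.4]{KS1} now gives $SS(F_\al)\cap\La=\La_{L_\al}$. Simplicity propagates along this connected manifold.

The shift is the degree of the intersection point above. Apart from the fixed contribution of $\ga$, it depends only on the graded pair formed by $T\ti L_\al$ and the cotangent fibre of $N$. By Proposition \ref{kappa}, this is a small deformation of the sum of the standard pair in $T^*B$ and a transverse pair of complex Lagrangian subspaces of $TS'$. Such pairs form a connected space, and their gradings are constant.
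\end{proof}

\begin{prop}\label{wrap}
For sufficiently small Floer data, $\ti\cC^\loc\simeq\Wr(T^*V,\ff)^\to(\bL_{\al_0},\ldots,\bL_{\al_m})$.
\end{prop}

\begin{proof}
Choose $\ep/2>c_0>\cdots>c_m>0$. Deform the translates of $\ga$ by $-c_a$, fixing their ends and keeping the integrals $\int e^sd\zeta$ equal to one another, to curves $\ga_a$ with the following properties. They pass through a common point $o$, they are straight with distinct slopes near $o$, and they are otherwise disjoint. For $a>b$ the point $o$ represents the continuation element in $HF^0(\ga_a,\ga_b)$. These curves are chosen before the Floer data.

The Lagrangians $\ti L'_a*\ga_a$ represent the objects $\bL_{\al_a}$. For $a>b$, a cofinal wrapping of the $a$-th never meets the $b$-th at infinity. So their directed Floer category is the directed subcategory of $\Wr(T^*V,\ff)$.

Their intersection points correspond to those of the $\ti L'_a$, with the same degrees. All polygons have small energy, as in Definition \ref{local}. Outside any fixed neighbourhood of the copy of $\La$ lying over $o$, the Lagrangians stay a definite distance apart. So (F3), applied first at the boundary and then in the interior, confines all polygons to such a neighbourhood.

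There we use the almost complex structures which send $\partial_s$ to $\partial_z$ and lift those of $\ti U$ to the contact planes. A polygon then projects to a polygon $v$ in $\ti U$. Conversely, replace the $\ga_a$ by their tangent lines at $o$. Lifts of $v$ are the solutions of
$$\bar\partial(s+iz)=-i(v^*\ti\la)^{0,1}$$
with affine linear boundary conditions. The linear part of this problem is the linearization at the constant polygon $o$. It has index zero, as all corners have degree zero, and it is injective by Stokes' theorem. So $v$ has exactly one lift, which is regular.

This lift has small energy, so by (F3) it stays where the $\ga_a$ agree with their tangent lines. Its sign is that of $v$, because the product of continuation elements is a continuation element. Hence the two directed categories have the same structure constants.
\end{proof}

From now on we tensor the $F_\al$ with $\C$. The next result is a form of the doubling construction of \cite{Gu,NS}.

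\begin{prop}\label{double}
The map $\Hom(F_\al,F_\be)\to R\Gamma(\La,\mh(F_\al,F_\be))$ is an isomorphism.
\end{prop}

\begin{proof}
Write $F=F_\al$ and $G=F_\be$. Moving the two copies of $\La$ independently by contact isotopies gives sheaves $G^{a,b}$ with microsupport in $\tr_a\La\cup\tr_b\La$, where $G=G^{0,\ep}$. Consider the continuation maps
$$G\to G^{0,2\ep}\to G^{\ep/2,5\ep/2}.$$
By Theorem \ref{isot}(b), the second map and the composite induce isomorphisms on $\Hom(F,-)$. So the first does too, and it is invertible in $\msh$ near $\La$. Also $\mh(F,G^{0,2\ep})$ is supported on $\La$. By Theorem \ref{isot}(c) and (a), the fibre of the map in the proposition is therefore
$$\Hom(F,G^{-\ep/2,3\ep/2})\cong\Hom(F,G^{-\rho,3\rho}).$$
The continuation map $F\to\tr_\rho F$ induces an isomorphism on $\Hom(-,G^{-\rho,3\rho})$. So it suffices to show that this map is zero.

Put $\rho'=\rho/(3\dim N+3)$. The front of $\La$ is compact and contains no vertical segment. So for small $\ep$, the support of $F$ contains no vertical segment of length $\rho'$. Over a small open set of $N$, the sheaf $F$ is then a direct sum of sheaves whose supports have height less than $3\rho'$. Over such a set, $F\to\tr_{3\rho'}F$ vanishes.

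Cover $N$ by $\dim N+1$ open sets, each a disjoint union of such small sets. If two composable morphisms vanish on open sets $O_1$ and $O_2$ respectively, their composite vanishes on $O_1\cup O_2$, as it factors there through a map between sheaves with disjoint supports. Hence $F\to\tr_\rho F$ is zero.
\end{proof}

For a closed set $C\subset\La$, let $\cS(C)$ be the dg category with objects $\al$ and
$$\hom(\al,\be)=R\Gamma(C,\mh(F_\be,F_\al)).$$
Theorem \ref{gps} and Propositions \ref{wrap} and \ref{double} give
\begin{equation}\label{FS}
\ti\cC^\loc\ot\C\simeq\cS(\La)^\to(\ba).
\end{equation}
We now transport the microsheaves $F_\al$ back along the isotopy of Proposition \ref{iota}. This does not change $\cS(C)$, and makes $\La$ agree near $B_Z$ with the Legendrian defined by $\kappa_\R$.

\subsection{From microsheaves to deformation quantization modules}\label{s2.4}

Apply \S\ref{s1.4} to $W=N^c$ and $X=N^c\times\C$. Let $\La^c_L\subset T^*X$ be the conic lift of $L^c$ defined by $H_L$. We regard $B_Z$ as a compact subset of $\bigcup_L\La_L^c$, lying at $\tau=1$ and $t=-h\circ\pi$.

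Morphisms of $\cE$-modules see only the monodromy invariants of vanishing cycles. To remove this restriction we adjoin the ring
$$\Nil=\C[\tau^c\ (c\in\C),\ \log\tau].$$
On $\Re\tau>0$, the principal branches define a ring $\cE^\Nil=\Nil\ot_{\C[\tau^{\pm1}]}\cE$ with a homomorphism to $\cE^\R$. Write $\cN^\Nil=\cE^\Nil\ot_\cE\cN$.

Define $\Nil\to\K$ by $\tau^c\mapsto T^{-\Re c}$ and $\log\tau\mapsto0$. Restrict scalars from $\cE^\Nil$ to $\Nil\ot\cW$, and then extend them to $\hW\ot_{\Ch}\K$. This is a dg functor sending $\cN^\Nil$ to $\widehat\cN\ot\K$.

\begin{lem}\label{nilsson}
Let $\cN,\cN'$ be simple $\cE$-modules along smooth conic Lagrangians through a point $p$ with $\tau=1$. Put
$$C=\RHom_{\cE^\Nil}(\cN^\Nil,\cN'^\Nil)_p=\RHom_\cE(\cN,\cN'^\Nil)_p.$$
Then the natural maps
$$C\to\RHom_\cE(\cN,\cE^\R\ot\cN')_p,\qquad C\ot_\C\K\to\RHom_{\hW}(\widehat\cN,\widehat\cN')_p\ot_{\Ch}\K$$
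are isomorphisms.
\end{lem}

\begin{proof}
Choose a local polarization transverse to both Lagrangians, and quantize the change of coordinates so as to fix $\tau$ \cite{PS}. Then $\cN,\cN'$ become $\cN_f,\cN_0$ twisted by powers $\tau^c$, and the twists disappear over $\cE^\Nil$. So assume $\cN=\cN_f$ and $\cN'=\cN_0$, with $f$ vanishing at the given point.

The ring $\Nil$ is the union of finitely generated $\C[\tau^{\pm1}]$-submodules $R$ stable under $\partial_\tau$. Each $R\ot\cN_0$ is regular holonomic, and $C=\varinjlim\RHom_\cE(\cN_f,R\ot\cN_0)_p$.

Put $H=\RHom_\cE(\cN_f,\cE^\R\ot\cN_0)|_{\C^*p}$. By \eqref{sol} it is a $\mh$ between $\C$-constructible sheaves, so its cohomology sheaves are local systems of finite rank. Let $R^\nabla$ be the local system of horizontal sections of $R$ on $\C^*$. Then $\cE^\R\ot(R\ot\cN_0)=R^\nabla\ot_\C(\cE^\R\ot\cN_0)$, so Theorem \ref{reg}(a) gives
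$$C=\varinjlim R\Gamma(\C^*,R^\nabla\ot H).$$
The representation $\varinjlim R^\nabla$ of $\pi_1(\C^*)=\Z$ is the space of exponential polynomials on $\Z$. The map $C\to H_p$ is induced by evaluation at $0$. Tensoring this space with a finite-dimensional representation gives an acyclic module, whose invariants are identified with that representation by evaluation. So the first map is an isomorphism.

For the second, Theorem \ref{reg}(a) lets us replace $\cN_0$ by its completion $\cO(\!(\hbar)\!)$. Use the Koszul resolution given by \eqref{graph}. Then $\RHom_{\hW}(\widehat\cN_f,\widehat\cN_0)_p$ is the twisted de Rham complex $D$ of Theorem \ref{reg}(b), and $C$ is the fibre of $\nabla=\partial_\tau-f$ acting on $D\ot_{\C[\tau^{\pm1}]}\Nil$.

As $H^jD$ is regular, $H^jD\ot\Nil$ has a horizontal basis over $\widehat\Nil=\Ch\ot_{\C[\tau^{\pm1}]}\Nil$. On $\widehat\Nil$ the operator $\partial_\tau$ is surjective with kernel $\C$. So $H^jC\ot_\C\widehat\Nil\to H^jD\ot\Nil$ is an isomorphism. Now extend scalars along $\widehat\Nil\to\K$.
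\end{proof}

Next we pass from $V$ to $X$. Consider the maps $V=N\times\R\xleftarrow{\Re}N\times\C\xrightarrow{i}X$, and put $\Psi=i_*\Re^{-1}$. The microsupport of $\Psi F$ is the preimage of that of $F$ in the coisotropic submanifold
$$\Gamma=\{\Im b=0,\ \Im\tau=0\}\subset T^*X,$$
whose reduction is $T^*V$. So $\Psi$ induces a functor on microsheaves along $B_Z$. It preserves the stalks of $\mh$ \cite[\S4.4]{KS1}.

\begin{lem}\label{realcx}
Near a point $p\in B_{L_\al}\cap B_{L_\be}$, let $G_\al,G_\be$ be simple microsheaves along $\La^c_{L_\al},\La^c_{L_\be}$. Then $\mh(\Psi F_\al,G_\al)|_{B_{L_\al}}$ is a shifted local system of rank one. Shift $G_\al,G_\be$ so that these local systems are in degree zero. Then composition with their generators gives isomorphisms
$$\mh(F_\be,F_\al)_p\xrightarrow{\ \sim\ }\mh(\Psi F_\be,G_\al)_p\xleftarrow{\ \sim\ }\mh(G_\be,G_\al)_p.$$
\end{lem}

\begin{proof}
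Replace the left hand term by $\mh(\Psi F_\be,\Psi F_\al)_p$. The statement then concerns simple objects along the $\La^c_L$ and along the saturations of $\La^c_L\cap\Gamma$ by the null leaves of $\Gamma$. So it is invariant under contact transformations which preserve the functions $b$ and $\tau$.

Choose Darboux coordinates on $S'$ in which both Lagrangians are graphs. Replace $\kappa$ by the product of this chart with the identity of $T^*B^c$. Up to shift, the objects become
$$G_\al=\C_{\{t+f_\al=0\}}\boxtimes\C_{B^c},\qquad\Psi F_\al=\C_{\{\Re(t+f_\al)\ge0\}}\boxtimes\C_B.$$
The second factors split off by the K\"unneth formula, each contributing a one-dimensional space, so we drop them. We check the two isomorphisms for the restriction maps $\Psi F_\al\to G_\al$. The case $\al=\be$ then shows that these maps are generators, and proves the first assertion.

For the left map, translate $t$ so that $f_\al=0$. The submersion $\Re$ is a closed embedding on the support of $G_\al$. So $\mh(\Re^{-1}F_\be,G_\al)_p=\mh(F_\be,\Re_*G_\al)_p$ by \cite[\S4.4]{KS1}. The map $F_\al\to\Re_*G_\al$ is $\C_{\{t\ge0\}}\to\C_{\{t=0\}}$, which is invertible in $\msh$ on $\tau>0$.

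For the right map, translate $t$ so that $f_\be=0$. By the formula for the stalks of microlocalization \cite[Th.~4.3.2]{KS1}, the map is
$$\varinjlim_{\phi<\pi/2}R\Gamma_{\{|\arg t|\le\phi\}}(G_\al)_x\longrightarrow R\Gamma_{\{\Re t\ge0\}}(G_\al)_x,$$
where $x$ is the image of $p$ and the sectors include $t=0$. As $G_\al$ is $\C$-constructible, the Milnor fibration theorem for the function $t$ shows that these local cohomology groups do not depend on the sector.
\end{proof}

Let $\si$ be an orientation of $L\in\fL$, with module $\cM_\si$. Give $\C^{2k-n}\times B^c$ the trivial orientation. By \S\ref{s1.4} there is a simple $\cE$-module $\cN_\si$ along $\La^c_L$ with
\begin{equation}\label{prod}
\widehat\cN_\si\cong\kappa_*\big(\cM_\si\boxtimes\cO_{\C^{2k-n}\times B^c}(\!(\hbar)\!)\big).
\end{equation}
Let $\cR$ be the dg category of the $\cE^\Nil|_{B_Z}$-modules $\cN_\si^\Nil|_{B_Z}$. Let $\DQ_B$ be the dg category of the $\hW|_{B_Z}$-modules $\widehat\cN_\si|_{B_Z}$. As $B_Z$ is compact, Lemma \ref{nilsson} gives
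\begin{equation}\label{RD}
\cR\ot_\C\K\simeq\DQ_B\ot_{\Ch}\K.
\end{equation}

\begin{prop}\label{RH}
Each $\al$ determines an orientation $\si(\al)$ of $L_\al$, such that $\al\mapsto\si(\al)$ extends to a cohomologically fully faithful $A_\infty$-functor $\cS(B_Z)\to\cR$.
\end{prop}

\begin{proof}
Put $L=L_\al$. It is spin, so it has an orientation $\si$. By \eqref{sol} and Lemma \ref{realcx},
$$\mathcal H=\RHom_\cE(\cN_\si,\Phi\Psi F_\al)|_{B_L}$$
is a shifted local system of rank one.

Near $B_L^\circ$ the Lagrangian $L^c$ is the graph of some $df$. There $\cN_\si$ is $\cN_f$ twisted by a $\Z_2$-bundle, by \eqref{graph}. By Lemma \ref{simple}, $F_\al$ is a fixed shift of $\C_{\{t+\Re f\ge0\}}$ twisted by a rank one local system defined over $\Z$. So on $B_L^\circ$ the monodromy of $\mathcal H$ is $\pm1$, and its degree is independent of $\al$. We shift all the $F_\al$ equally to make this degree zero.

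By \eqref{pi1}, $\mathcal H$ comes from a class in $H^1(L;\Z_2)$. Twisting $\si$ by this class gives an orientation $\si(\al)$ for which $\mathcal H$ is trivial. A nonzero section of $\mathcal H$ is then a morphism of $\cE^\Nil|_{B_Z}$-modules
$$e_\al:\cN^\Nil_{\si(\al)}\to\Phi\Psi F_\al.$$
These morphisms induce maps of sheaves on $B_Z$
$$\RHom_{\cE^\Nil}(\cN^\Nil_{\si(\al)},\cN^\Nil_{\si(\be)})\to\RHom_{\cE^\Nil}(\cN^\Nil_{\si(\al)},\Phi\Psi F_\be)\leftarrow\mh(F_\be,F_\al).$$
All three sheaves vanish off $B_{L_\al}\cap B_{L_\be}$. At a point of this set, \eqref{sol} and the first isomorphism of Lemma \ref{nilsson} identify the two maps with those of Lemma \ref{realcx}. So they are isomorphisms. Take sections over $B_Z$ and apply Lemma \ref{comma}.
\end{proof}

\begin{prop}\label{localthm}
For all sufficiently small Floer data, $\cC^\loc\ot\K\simeq\DQ(\fL)^\to(\si\ba)\ot\K$.
\end{prop}

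\begin{proof}
Extend scalars to $\K$ and pass to directed categories. Propositions \ref{lift} and \ref{RH}, together with \eqref{FS} and \eqref{RD}, give a zigzag
$$\cC^\loc\to\ti\cC^\loc\simeq\cS(\La)\to\cS(B_Z)\simeq\cR\simeq\DQ_B\leftarrow\DQ(\fL).$$
The middle arrow is restriction, and the last is the functor in \eqref{prod}. The first arrow is a $4k$-equivalence. We check that the other two are as well.

Put $P=\RHom_{\hW_S}(\cM_\si,\cM_{\si'})$, which lies in degrees $\ge0$. In a polarization it is a twisted de Rham complex, and the external product in \eqref{prod} only adds variables on which the function does not depend. By the Poincar\'e lemma, the last arrow is $R\Gamma(Z,P)\to R\Gamma(B_Z,\pi^{-1}P)$. By proper base change and the vanishing of the cohomology of the fibres of $\pi$, it is a $4k$-equivalence.

Locally, $(\ti U,\{\ti L\})$ is the product of $(U,\fL)$ with a cotangent bundle and its zero section. The $F_\al$ are simple, so the cohomology sheaves of $\mh(F_\be,F_\al)$ are locally constant along the fibres of $\La\to Z$. They lie in degrees $\ge0$, by Lemma \ref{nilsson} and the proof of Proposition \ref{RH}. Now $\La\to B_Z$ is a bundle of spheres of dimension $4k+2n$, and $B_Z$ is a section. So restriction is a $4k$-equivalence.

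Both ends of the zigzag have cohomology in degrees $[0,3n]$, and $4k>3nm$. Lemma \ref{trunc} applies.
\end{proof}

\subsection{From the local to the global Fukaya category}\label{s2.5}

After perturbation there may be polygons which leave $U$. We show that they do not change the quasi-isomorphism class. The first step is a version of the locality theorem of \cite{SV}.

\begin{lem}\label{gap}
Given $E>0$, for sufficiently small Floer data every polygon of energy at most $E$ lies in $U$.
\end{lem}

\begin{proof}
Otherwise there are data tending to the unperturbed ones, and polygons $u_j$ of energy $\le E$ leaving $U$. Parametrize them by the unit disc so that $u_j(0)\notin U$. Pass to a subsequence for which the corners and the energy measures converge. Energy cannot concentrate at an interior point, as rescaling would give a nonconstant $J_\theta$-holomorphic sphere.

So a further subsequence converges smoothly away from finitely many boundary points, namely the limits of the corners and the points of concentration. The limit is a $J_\theta$-holomorphic map of finite energy, with boundary components on members of $\fL$, and it sends $0$ outside $U$. It is therefore nonconstant, contradicting Lemma \ref{const}.
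\end{proof}

\begin{prop}\label{global}
$\cF(\fL)^\to(\ba)\simeq\DQ(\fL)^\to(\si\ba)\ot\K$.
\end{prop}

\begin{proof}
Take a sequence of small Floer data tending to the unperturbed ones, with categories $\cC_j$ and $\cC_j^\loc$. Rescale each generator $x\in L'_a\cap L'_b$ by $T^{\pm(h_a-h_b)(x)}$, so that polygons in $U$ have weight $1$. The exponents tend to zero. By Lemma \ref{gap}, the structure constants of $\cC_j$ and $\cC_j^\loc$ now differ by terms of valuation $\ge E_j$, where $E_j\to\infty$.

By Proposition \ref{localthm}, the minimal models of the $\cC_j^\loc\ot\C$ become isomorphic over $\K$. By the Nullstellensatz they are isomorphic over $\C$. Call this common model $(H,\fm_\infty)$. Transfer the structure of $\cC_j$ to $H\ot\K$ by homological perturbation, using contractions and isomorphisms defined over $\C$. We get structures $\fm_j$, possibly with nonzero differential, such that $\fm_j\to\fm_\infty$ in the valuation topology. All maps in the transfer have valuation $\ge0$.

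By (F2) there are functors $g_j:(H\ot\K,\fm_1)\to(H\ot\K,\fm_j)$, and linear maps $g'_j,k_j$, all uniformly bounded, with
$$g_j^1g'_j=1+\fm_j^1k_j+k_j\fm_j^1.$$
Since $\fm_j^1\to0$, for large $j$ the map $g^1_j$ is invertible with bounded inverse. So $g_j$ lies in the group $G$ of \S\ref{s1.1}, the $g_j^{\pm1}$ are bounded, and $\fm_j=g_j\fm_1$. As $G$ acts linearly,
$$g_j\fm_1\to\fm_\infty,\qquad g_j^{-1}\fm_\infty=\fm_1+g_j^{-1}(\fm_\infty-\fm_j)\to\fm_1.$$
Thus the orbits of $\fm_1$ and $\fm_\infty$ have the same Zariski closure. An orbit is open in its closure, so the two orbits coincide. The result follows from (F1) and Proposition \ref{localthm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take an infinite sequence running periodically through all objects of $\cF(\fL)$. Apply Proposition \ref{global} to its initial segments. The map $\si$ may depend on the segment, but there are finitely many possibilities, so one of them occurs infinitely often. Every finite sequence is a subsequence of all sufficiently long initial segments, so this $\si$ works for all $\ba$. By Lemma \ref{finite}, $\si$ extends to a cohomologically fully faithful functor $\cF(\fL)\to\DQ(\fL)\ot\K$.

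If $\al,\be$ are different spin structures on the same $L$, then $HF^0(\al,\be)=0$, and so $\si(\al)\ne\si(\be)$. Spin structures and orientations on $L$ both exist exactly when $w_2(L)=0$, and both then form torsors under the finite group $H^1(L;\Z_2)$. Hence $\si$ is bijective.
\end{proof}

\section{Floer cohomology, vanishing cycles and formality}\label{s3}

\begin{thm}\label{second}
Let $(S,\Om)$ and $\fL$ be as in Theorem \ref{main}.

\noindent{\bf(a)} Let $L,M\in\fL$ carry spin structures, and the corresponding orientations. Then
$$HF^{j+n}(L,M)\cong\mathbb H^j(L\cap M,P^\bullet_{L,M})\ot_\C\K.$$

\noindent{\bf(b)} If the members of $\fL$ are K\"ahler and have clean pairwise intersections, then $\cF(\fL)$ is formal.

\noindent{\bf(c)} Up to quasi-equivalence, $\cF(\fL)$ is unchanged if $\Om$ is replaced by $c\,\Om$ with $c\in\C^*$.
\end{thm}

\begin{proof}
Gunningham and Safronov \cite{GS} prove that
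$$\RHom_{\hW_S}(\cM_L,\cM_M)[n]\cong P^\bullet_{L,M}\ot_\C\Ch$$
for the modules of oriented Lagrangians $L,M$. With Theorem \ref{main} this gives (a). Mladenov \cite[Th.~1.2.1]{Ml} proves that $\DQ(\fL)$ is formal under the hypotheses of (b), so (b) follows in the same way.

Rescaling $\Om$ changes $\DQ(\fL)$ by rescaling $\hbar$, which extends to a $\C$-linear automorphism of $\K$. By Proposition \ref{localthm}, every finite directed subcategory of $\DQ(\fL)\ot\K$ is defined over $\C$. So its quasi-isomorphism class is unchanged by this automorphism. Lemma \ref{finite} and Theorem \ref{main} give (c).
\end{proof}

\begin{rem}
By (c), the results do not depend on the sign conventions relating $\om$, $\Om$ and $\hbar$. Spin structures and square roots of $K_L$ are also related by a classical bijection. We have not shown that $\si$ can be taken to be this one.
\end{rem}

\section{Relation with other works and further research}\label{s4}

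\heading{The work of Solomon and Verbitsky \cite{SV} and of Mladenov \cite{Ml}}

The use of a generic angle $\theta$ to exclude holomorphic curves is due to Solomon and Verbitsky, and Lemmas \ref{const} and \ref{gap} are variants of their main theorems. They identify the $A_\infty$-algebra of one complex Lagrangian with its de Rham algebra, and compute Floer cohomology for clean intersections. They also suggest that the whole category should depend only on a neighbourhood of the Lagrangians, which \S\ref{s2.5} confirms. Mladenov formulates the comparison with $\DQ(\fL)$, and proves the formality theorem which we transfer to Floer theory.

\heading{The work of Gunningham and Safronov \cite{GS} and of C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS}}

Gunningham and Safronov construct the category expected by Joyce from deformation quantization modules, and describe its relation to Floer theory in $S$ as more subtle. The regular $\hbar$-connection in Lemma \ref{nilsson} is also central to their work. C\^ot\'e, Kuo, Nadler and Shende globalize the microlocal Riemann--Hilbert correspondence of Andronikof and Waschkies \cite{Wa}, as an equivalence of abelian categories. For symplectic manifolds with a suitable scaling action, they deduce an embedding of ordinary categories into the degree zero part of a Fukaya category. Theorem \ref{main} needs no scaling action or exactness, and includes all degrees and higher products.

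\heading{The work of Ganatra, Pardon and Shende \cite{GPS3} and of Nadler and Shende \cite{NS}}

The ideas of embedding in a large cosphere bundle and doubling come from these papers, building on Shende \cite{Sh} and Guillermou \cite{Gu}. The comparison in \cite{GPS3} assumes a stable polarization. On the sheaf side, \cite{NS} removes this assumption by descent from the Lagrangian Grassmannian bundle. Here the fibre $\Sp(2k)/\Sp(k)$ makes descent unnecessary in characteristic zero. The linear lifting argument in Proposition \ref{wrap} follows Dimitroglou Rizell \cite{DR}. A related comparison between Floer theory on a symplectic manifold and on its prequantization is due to Kuwagaki, Petr and Shende \cite{KPS}. The localization in Lemma \ref{finite} goes back to Abouzaid and Seidel.

\heading{Singular Lagrangians and monodromy}

The correspondence of \cite{KoSo} should include singular Lagrangians, for which even the objects on the Floer side need a new definition. It would also be interesting to identify the monodromy of $P^\bullet_{L,M}$ with the automorphism of Floer cohomology obtained by rotating $\Om$ through a full turn. This automorphism should govern the descent of Theorem \ref{main} from $\K$ to $\Ch$.

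\begin{thebibliography}{99}
\small
\bibitem{BCS} P. Biran, O. Cornea and E. Shelukhin, {\it Lagrangian shadows and triangulated categories}, Ast\'erisque 426 (2021).
\bibitem{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce and B. Szendr\H{o}i, {\it Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015).
\bibitem{Bu} V. Bussi, {\it Categorification of Lagrangian intersections on complex symplectic manifolds using perverse sheaves of vanishing cycles}, arXiv preprint, 2014.
\bibitem{CKNS} L. C\^ot\'e, C. Kuo, D. Nadler and V. Shende, {\it The microlocal Riemann--Hilbert correspondence for complex contact manifolds}, arXiv:2406.16222.
\bibitem{DK} A. D'Agnolo and M. Kashiwara, {\it On quantization of complex symplectic manifolds}, Comm. Math. Phys. 308 (2011).
\bibitem{DS} A. D'Agnolo and P. Schapira, {\it Quantization of complex Lagrangian submanifolds}, Adv. Math. 213 (2007).
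\bibitem{DR} G. Dimitroglou Rizell, {\it Lifting pseudo-holomorphic polygons to the symplectisation of $P\times\R$ and applications}, Quantum Topol. 7 (2016).
\bibitem{GPS1} S. Ganatra, J. Pardon and V. Shende, {\it Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES 131 (2020).
\bibitem{GPS2} S. Ganatra, J. Pardon and V. Shende, {\it Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
\bibitem{GPS3} S. Ganatra, J. Pardon and V. Shende, {\it Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).
\bibitem{Go} M. Gotay, {\it On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. 84 (1982).
\bibitem{Gu} S. Guillermou, {\it Sheaves and symplectic geometry of cotangent bundles}, arXiv:1905.07341.
\bibitem{GKS} S. Guillermou, M. Kashiwara and P. Schapira, {\it Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
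\bibitem{GS} S. Gunningham and P. Safronov, {\it Deformation quantization and perverse sheaves}, arXiv:2312.07595.
\bibitem{Ka} A. Kapustin, {\it A-branes and noncommutative geometry}, arXiv:hep-th/0502212.
\bibitem{KK} M. Kashiwara and T. Kawai, {\it On holonomic systems of microdifferential equations III}, Publ. RIMS 17 (1981).
\bibitem{KS1} M. Kashiwara and P. Schapira, {\it Sheaves on manifolds}, Springer, 1990.
\bibitem{KS2} M. Kashiwara and P. Schapira, {\it Ind-sheaves, distributions, and microlocalization}, arXiv:math/9906200.
\bibitem{KS3} M. Kashiwara and P. Schapira, {\it Constructibility and duality for simple holonomic modules on complex symplectic manifolds}, Amer. J. Math. 130 (2008).
\bibitem{KSIW} M. Kashiwara, P. Schapira, F. Ivorra and I. Waschkies, {\it Microlocalization of ind-sheaves}, arXiv:math/0407371.
\bibitem{KoSo} M. Kontsevich and Y. Soibelman, {\it Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, arXiv preprint, 2024.
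\bibitem{KL} C. Kuo and W. Li, {\it Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.
\bibitem{KPS} T. Kuwagaki, A. Petr and V. Shende, {\it On Fukaya categories and prequantization bundles}, arXiv preprint, 2024.
\bibitem{Ml} B. Mladenov, {\it Differential graded categories in holomorphic symplectic geometry}, arXiv:2604.06630.
\bibitem{NS} D. Nadler and V. Shende, {\it Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.
\bibitem{PS} P. Polesello and P. Schapira, {\it Stacks of quantization-deformation modules on complex symplectic manifolds}, Int. Math. Res. Not. (2004).
\bibitem{SS} C. Sabbah and M. Saito, {\it Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems}, arXiv:1212.0436.
\bibitem{Se} P. Seidel, {\it Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.
\bibitem{Sh} V. Shende, {\it Microlocal category for Weinstein manifolds via the h-principle}, Publ. RIMS 57 (2021).
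\bibitem{Si} J.-C. Sikorav, {\it Some properties of holomorphic curves in almost complex manifolds}, in {\it Holomorphic curves in symplectic geometry}, Birkh\"auser, 1994.
\bibitem{SV} J. Solomon and M. Verbitsky, {\it Locality in the Fukaya category of a hyperk\"ahler manifold}, Compos. Math. 155 (2019).
\bibitem{Wa} I. Waschkies, {\it Microlocal Riemann--Hilbert correspondence}, Publ. RIMS 41 (2005).
\end{thebibliography}

\end{document}
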